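\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}{Conjecture}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\A}{\mathbb A}
\newcommand{\B}{\mathbb B}
\newcommand{\PP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\mld}{\operatorname{mld}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\codim}{\operatorname{codim}}
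\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\reg}{\mathrm{reg}}

\title{Holomorphic Disks and Minimal Log Discrepancies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Ambro's conjecture that minimal log discrepancies are lower
semicontinuous. We also prove Shokurov's conjecture that the minimal log
discrepancy at a point of an $n$-dimensional variety is at most $n$, and
at most $n-1$ if the point is singular. The method is a local form of
bend-and-break for holomorphic disks. Free rational curves on singular
Fano varieties allow us to move disks off the singular locus, and log
discrepancies then appear as codimensions in a finite-dimensional family
of disks. In the extremal case, boundary-unitary frames along the disks
show that the singularity is a finite quotient.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

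\section{Introduction and main results}

\subsection{The local problem}

We bound the log discrepancies of a singularity by deforming holomorphic
disks through it. All varieties are defined over $\C$.

Mori's bend-and-break \cite{Mori} gives rational curves of anticanonical
degree at most $n+1$ on a Fano $n$-fold. Du, Guo and Xie \cite{DGX}
recently found an analytic counterpart, in which disks with free boundary
take the place of complete curves. Unlike complete curves, disks exist in
every neighborhood of a singular point. This makes them suitable for the
local analogue of Mori's bound, which is a long-standing problem in
birational geometry.

A \emph{pair} $(X,\Delta)$ consists of a normal variety and an effective
$\R$-divisor such that $K_X+\Delta$ is $\R$-Cartier. A prime divisor $E$
on a resolution $\pi:Y\to X$ has \emph{center} $\pi(E)$ and \emph{log
discrepancy}
\[
 a(E;X,\Delta)=1+\ord_E\bigl(K_Y-\pi^*(K_X+\Delta)\bigr).
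\]
The pair is \emph{log canonical} if all these numbers are nonnegative.
For an irreducible closed subset $W\subsetneq X$, the \emph{minimal log
discrepancy} $\mld_W(X,\Delta)$ is the infimum of $a(E;X,\Delta)$ over the
divisors with center exactly $W$. One sets $\mld_X(X,\Delta)=0$. For the
other standard terms we follow \cite{KollarSing}.

A smooth point of an $n$-fold has minimal log discrepancy $n$. If $F$ is
a Fano manifold with $-K_F=\iota L$, the vertex of the cone over $(F,L)$
has minimal log discrepancy $\iota$. Thus the first conjecture below
extends the Kobayashi--Ochiai bound for the index of a Fano manifold to
arbitrary singularities.

\begin{conjecture}[Shokurov \cite{Sho88,Sho02}]\label{conj:Shokurov}
At a closed point $x$ of an $n$-dimensional pair,
$\mld_x(X,\Delta)\le n$. If $\mld_x(X,\Delta)>n-1$, then $X$ is smooth
at $x$.
\end{conjecture}

\begin{conjecture}[Ambro \cite{Ambro}]\label{conj:Ambro}
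The function $x\mapsto\mld_x(X,\Delta)$ on the closed points of $X$ is
lower semicontinuous in the Zariski topology.
\end{conjecture}

Conjecture~\ref{conj:Ambro} is one of the two local statements to which
Shokurov reduced the termination of flips \cite{Sho04}. The other is the
ascending chain condition for minimal log discrepancies.

Both conjectures hold in dimension at most three, by the classification
of terminal singularities, and for toric pairs; see \cite{Ambro}. Using
arc spaces, lower semicontinuity was proved for smooth $X$ by Ein,
Musta\c{t}\u{a} and Yasuda \cite{EMY}, and for local complete
intersections by Ein and Musta\c{t}\u{a} \cite{EM}. Nakamura
\cite{Nakamura} treated quotient singularities, and Nakamura and Shibata
\cite{NS22} treated klt hyperquotient singularities. Li and Zhou
\cite{LiZhou} proved the bound $\mld_x\le n$ for isolated Fano cone
singularities by counting deformations of orbifold rational curves. To
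our knowledge, both conjectures have remained open in every dimension
$n\ge4$.

\subsection{Main results}

We prove both conjectures in all dimensions.

\begin{theorem}\label{thm:lsc}
Let $(X,\Delta)$ be a log canonical pair, and let $W'\subset W$ be
irreducible closed subsets of $X$. Then
\[
 \mld_{W'}(X,\Delta)\le\mld_W(X,\Delta)+\dim W-\dim W'.
\]
In particular, $x\mapsto\mld_x(X,\Delta)$ is lower semicontinuous on the
closed points of $X$.
\end{theorem}

\begin{theorem}\label{thm:bound}
Let $(X,\Delta)$ be a log canonical pair of dimension $n$, and let
$x\in X$ be a closed point. Then $\mld_x(X,\Delta)\le n$. If $X$ is
singular at $x$, then $\mld_x(X,\Delta)\le n-1$.
\end{theorem}

The log canonical hypothesis is harmless. The conjectures are trivial for
curves, and for $n\ge2$ one has $\mld_x=-\infty$ on the closed set where
the pair is not log canonical. The two bounds in Theorem~\ref{thm:bound}
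are attained by smooth points and by ordinary double points.

Theorem~\ref{thm:lsc} concerns one fixed pair; its analogue for the
fibers of a family is false \cite{NS24}. We do not treat the ascending
chain condition, or Shokurov's further prediction describing the
singularities with $\mld_x=n-1$.

Apart from standard results, the proofs use one theorem from a recent
preprint. A nonconstant map $g:\PP^1\to V$ to a smooth variety is
\emph{free} if $g^*T_V$ is globally generated.

\begin{theorem}[Z.~Xu {\cite[Theorem~1.1]{Xu}}]\label{thm:Xu}
The smooth locus of every klt Fano variety contains a free rational
curve.
\end{theorem}

The surface case is due to Keel and McKernan \cite{KM}. Related results
for Campana orbifolds were obtained by Lehmann and Tanimoto \cite{LT} and
by Chen and Tseng \cite{CT}.

\subsection{The disk operations and the dimension count}

On a smooth variety, the arcs that meet a divisor $E$ over $X$
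transversally form a set of codimension $a(E;X,0)$ in the arc space. If
$E$ has center $W$, moving the origin of such an arc to a given point of
$W$ imposes at most $\dim W$ conditions. This is the mechanism behind
\cite{EMY}. On a singular variety the count meets an obstruction: as the
origin approaches the given point, the whole arc might be forced into the
singular locus.

We show that this can be avoided. On a resolution, it is easy to move the
center of a disk to a point over $x$ if the disk is allowed a second
contact with the exceptional locus. That contact may have any prescribed
multiplicity. Our first operation removes a contact of sufficiently
divisible multiplicity by an arbitrarily small deformation in $X$. We
contract the exceptional divisors one at a time, and at each contraction
we graft a rational curve from a log Fano fiber onto the disk. The idea
of descending curves along a relative minimal model program is taken from
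\cite{Xu,CT}, where it is applied to complete rational curves.

The second operation cuts the space of disks down to finite dimension, by
fixing the high Laurent coefficients near the boundary. This is an
analytic relative of the finite-dimensional models of arc spaces in
\cite{GK,Drinfeld}. Riemann--Roch on $\PP^1$ then computes the dimension
of each contact locus. Since the boundary loops stay close to one
another, their winding numbers agree, and the dimensions differ exactly
by log discrepancies. This gives Theorem~\ref{thm:lsc}.

For Theorem~\ref{thm:bound} there remains an extremal case, in which
passing through $x$ imposes the full number $n$ of conditions on a disk.
It is the local counterpart of the situation in the
Cho--Miyaoka--Shepherd-Barron characterization of projective space
\cite{CMSB}. Here we use the boundary-unitary frames of \cite{BR}, which
are also central to \cite{DGX}. They show that the derivatives of $n$
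suitable disks form a frame of the tangent sheaf on a finite cover of the
singularity. It follows that the singularity is a finite quotient.

\smallskip\noindent\textbf{Plan of the paper.}
Section~\ref{sec:count} states three propositions on disks and deduces
the main theorems from them. They are proved in
Sections~\ref{sec:smoothing}, \ref{sec:slices} and~\ref{sec:frames}.
Section~\ref{sec:applications} gives consequences for flips and for
contact links.

\section{Log discrepancies as codimensions}\label{sec:count}

\subsection{Disks and the smoothing operation}\label{subsec:setting}

The following setting is used through Section~\ref{sec:frames}. Let
$X\subset\C^N$ be an affine, $\Q$-factorial, terminal variety of dimension
$n\ge2$, and let $x\in X$ be a closed point. We assume that
$\cO_X(rK_X)$ has a generator $\Omega$ for some $r\ge1$, and we write
$a(E)=a(E;X,0)$.

Let $\pi:Y\to X$ be a projective resolution. Let $D=\sum D_j$ be a reduced
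simple normal crossings divisor containing the exceptional locus, such
that $\pi^{-1}(x)$ is a union of components of $D$. Since $X$ is
$\Q$-factorial, the exceptional locus is a divisor. Its image $\Sigma$
contains $x$ and $\Sing X$. Since $X$ is terminal, the $\Q$-divisor
\[
 K_{Y/X}=\sum_j\bigl(a(D_j)-1\bigr)D_j
\]
is effective, with support $\pi^{-1}(\Sigma)$.

Write $\D=\{|z|<1\}$. A \emph{disk} is a continuous map
$f:\overline\D\to X$, holomorphic in $\D$, with
$f(\partial\D)\cap\Sigma=\varnothing$. We give the set of disks the
topology of uniform convergence. A disk meets $\Sigma$ at finitely many
points of $\D$ and has a unique lift $\tilde f:\overline\D\to Y$. The lift
need not depend continuously on $f$. Put
\[
 \kappa(f)=\deg\tilde f^*K_{Y/X},\qquad
 \mu_j(f)=\ord_0\tilde f^*D_j,
\]
where the second definition is used only when $\tilde f$ is not contained
in $D$. Then $\kappa(f)=0$ exactly when $f$ avoids $\Sigma$. Discarding
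the contacts away from the origin gives
\begin{equation}\label{eq:contacts}
 \kappa(f)+\sum_j\mu_j(f)\ \ge\ \sum_j\mu_j(f)\,a(D_j).
\end{equation}

\begin{proposition}\label{prop:smoothing}
There are an integer $m\ge1$ and a Zariski closed set $Z\subset Y$ of
codimension at least two with the following property. Let $f$ be a disk
such that, on $\overline\D\setminus\{0\}$, the lift $\tilde f$ avoids $Z$
and meets each exceptional divisor only with multiplicities divisible by
$m$. Then $f$ is a uniform limit of disks $g$ such that
\[
 g(\overline\D\setminus\{0\})\cap\Sigma=\varnothing
\]
and $\tilde g$ has the same $1$-jet at $0$ as $\tilde f$.
\end{proposition}

\subsection{Finite-dimensional slices}\label{subsec:slices}

Let $U\subset Y$ be a holomorphic coordinate chart, identified with an
open subset of $\C^n$. A \emph{reference disk} is a disk $f_0$ with
$f_0(0)=x$ whose lift is holomorphic near $\overline\D$, takes values in
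$U$, and meets $D$ only at $z=0$.

Let $\A=\{1/2\le|z|\le1\}$, and let $H$ be the Banach space of continuous
maps $\A\to\C^n$ that are holomorphic in the interior. Separating the
Laurent terms of degree $<k$ from those of degree $\ge k$ gives a
decomposition $H=H_{<k}\oplus H_{\ge k}$, with bounded projections
$P_{<k}$ and $P_{\ge k}$.

The map $\pi$ is an isomorphism near $\tilde f_0(\A)$. Hence, for $f$ in a
small neighborhood $\cD$ of $f_0$ in the space of disks, $\tilde f(\A)$
lies in $U\setminus D$, and
\[
 w_f=\tilde f|_\A\in H
\]
depends continuously on $f$. For a fixed $k$, the \emph{slice} through
$f\in\cD$ is
\[
 \cM(f)=\{g\in\cD:\ P_{\ge k}w_g=P_{\ge k}w_f\}.
\]

\begin{proposition}\label{prop:slices}
Given a reference disk $f_0$, one can choose $k$ and $\cD$ so that each
slice is a finite-dimensional analytic set parametrizing a holomorphic
family of disks, and the following statements hold with
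$d=nk+\kappa(f_0)\in\Q$.
\begin{enumerate}
\item[(i)] Let $\cC\subset\cD$ be defined by polynomial equations in the
Taylor coefficients of $f:\D\to\C^N$ at $0$. Then
$f\mapsto\dim_f(\cC\cap\cM(f))$ is upper semicontinuous on $\cC$.
\item[(ii)] Each $f\in\cD$ lies on a complex manifold of dimension
$d-\kappa(f)$, contained in $\cM(f)$, along which the lifts to $Y$ vary
holomorphically.
\item[(iii)] If $S$ is an irreducible locally closed analytic subset of a
slice, then for general $f\in S$,
\[
 \dim S\le d-\kappa(f)-\sum_j\mu_j(f).
\]
\end{enumerate}
\end{proposition}

The last proposition treats the extremal case.

\begin{proposition}\label{prop:extremal}
In the situation of Proposition~\ref{prop:slices}, let
$\cM^*\subset\cM(f_0)$ be an irreducible analytic germ at $f_0$ of
dimension $d$. Suppose that $\{f\in\cM^*:f(0)=x\}$ has dimension $d-n$.
Then the analytic germ $(X,x)$ is isomorphic to $(\C^n/G,0)$ for a finite
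group $G\subset\operatorname{GL}_n(\C)$.
\end{proposition}

\subsection{Proofs of the main theorems}

We use two elementary facts from \cite[Section~2]{Ambro}. For a log
canonical pair, the function $x\mapsto\mld_x$ takes finitely many values,
on constructible sets. Moreover,
\begin{equation}\label{eq:generic}
 \mld_x(X,\Delta)=\mld_W(X,\Delta)+\dim W
 \quad\text{for a general closed point }x\in W.
\end{equation}

Every log canonical pair $(X,\Delta)$ also has, locally on $X$, a
projective birational model $\nu:X'\to X$ such that
\begin{equation}\label{eq:model}
 X'\text{ is $\Q$-factorial and terminal},\qquad
 K_{X'}+\Delta'=\nu^*(K_X+\Delta),\qquad \Delta'\ge0.
\end{equation}
To obtain it, take a $\Q$-factorial dlt model, and then a $\Q$-factorial
terminalization of its underlying klt variety
\cite[Section~1.4]{KollarSing}, \cite[Corollary~1.4.3]{BCHM}. Every
divisor has the same log discrepancy for the two pairs.

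\begin{proof}[Proof of Theorem~\ref{thm:lsc}]
We shall prove that
\begin{equation}\label{eq:goal}
 \mld_x(X,\Delta)\le a(E;X,\Delta)+\dim W
\end{equation}
whenever $E$ is a divisor with center $W$ and $x\in W$ is a closed point.
Taking for $E$ a prime divisor on $X$ through $x$ gives $\mld_x\le n$.
Thus $\mld_x\le\mld_W+\dim W$ for all $W\ni x$, including $W=X$. For a
general $x\in W'$ this is the stated inequality, by \eqref{eq:generic}.
It also says that the constructible function $\mld_x$ never exceeds its
generic value on an irreducible closed set, which is lower
semicontinuity.

\smallskip\noindent\emph{Reduction to the terminal case.}
Suppose that \eqref{eq:goal} holds on the model \eqref{eq:model}. Let
$W_1$ be the center of $E$ on $X'$, and let $W_2$ be a component of the
fiber of $W_1\to W$ over $x$. Then $\dim W_2\ge\dim W_1-\dim W$. For a
general $x'\in W_2$,
\begin{align*}
 \mld_x(X,\Delta)&\le\mld_{W_2}(X',\Delta')
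   =\mld_{x'}(X',\Delta')-\dim W_2\\
 &\le a(E;X,\Delta)+\dim W_1-\dim W_2\le a(E;X,\Delta)+\dim W.
\end{align*}
We may therefore assume that $X$ is $\Q$-factorial and terminal. We may
also assume $\dim W>0$, so that $n\ge2$.

After shrinking $X$ about $x$, we are in the setting of
Section~\ref{subsec:setting}, and
$\Delta=\sum\delta_i\operatorname{div}(h_i)$ with $\delta_i\ge0$ and
regular functions $h_i$. Choose $Y$ and $D$ so that $E=D_1$ and $D$
contains the zeros of every $h_i\circ\pi$. Let $m$ and $Z$ be given by
Proposition~\ref{prop:smoothing}.

\smallskip\noindent\emph{Moving the center to $x$.}
Since $x\in\pi(D_1)$, the divisor $D_1$ meets a component $D_2\ne D_1$ of
$\pi^{-1}(x)$. About a general point of $D_1\cap D_2$, choose a chart $U$
in which
\[
 D_1=\{w_1=0\},\quad D_2=\{w_2=0\},\quad D=D_1+D_2,\quad
 Z\subset D_1\cap D_2.
\]
Rescale the coordinates so that $U$ contains a large polydisk. For small
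$t\in\C$, define disks by
\[
 \tilde f_t(z)=\bigl(z,(z-t)^m,0,\ldots,0\bigr).
\]
Then $f_0$ is a reference disk, and we apply
Proposition~\ref{prop:slices} to it. Let
\[
 \cC=\{f\in\cD:\ f(0)\in W,\ \ \ord_0(h_i\circ f)\ge\ord_{D_1}h_i
 \text{ for all }i\}.
\]
This set contains every $f\in\cD$ with $\tilde f(0)\in D_1$.

For $t\ne0$, the disk $f_t$ satisfies the hypothesis of
Proposition~\ref{prop:smoothing}. Letting $t\to0$, we obtain disks $g$
arbitrarily close to $f_0$ that avoid $\Sigma$ away from the origin. At
the origin their lifts meet $D_1$ transversally and meet no other $D_j$.
Hence $\kappa(g)=a(D_1)-1$. On the manifold through $g$ given by
Proposition~\ref{prop:slices}(ii), the condition $\tilde f(0)\in D_1$ is
one equation. Therefore $\dim_g(\cC\cap\cM(g))\ge d-a(D_1)$, and part~(i)
gives
\[
 \dim_{f_0}\bigl(\cC\cap\cM(f_0)\bigr)\ge d-a(D_1).
\]

\smallskip\noindent\emph{Counting conditions.}
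Near $x$, the point $x$ is cut out of $W$ set-theoretically by $\dim W$
functions. So $\cC\cap\cM(f_0)$ contains an irreducible analytic set $S$
of disks centered at $x$, with
\[
 \dim S\ge d-a(D_1)-\dim W.
\]
Let $f\in S$ be general and put $\mu_j=\mu_j(f)$. By
Proposition~\ref{prop:slices}(iii) and \eqref{eq:contacts},
\[
 \sum_j\mu_j\,a(D_j)\le a(D_1)+\dim W.
\]
Since $f\in\cC$, we also have
$\sum_j\mu_j\ord_{D_j}h_i=\ord_0(h_i\circ f)\ge\ord_{D_1}h_i$. Multiplying
by $\delta_i$ and subtracting yields
\[
 \sum_j\mu_j\,a(D_j;X,\Delta)\le a(D_1;X,\Delta)+\dim W.
\]
All terms on the left are nonnegative. Because $f(0)=x$, some $D_j$ with
center $x$ has $\mu_j\ge1$. This proves \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bound}]
The bound $\mld_x\le n$ was obtained above. Suppose that
$\mld_x(X,\Delta)>n-1$; we must show that $x$ is smooth, and may assume
$n\ge2$. If the fiber $\nu^{-1}(x)$ of the model \eqref{eq:model}
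contained a curve $C$, Theorem~\ref{thm:lsc} would give
$\mld_x(X,\Delta)\le\mld_C(X',\Delta')\le n-1$. So $\nu$ is an isomorphism
near $x$. We may thus work in the setting of
Section~\ref{subsec:setting}, with $\mld_x(X,0)>n-1$.

Take a component $D_1$ of $\pi^{-1}(x)$. About a general point of $D_1$,
choose a chart disjoint from $Z$ in which $D=\{w_1=0\}$. After rescaling,
put
\[
 \tilde f_t(z)=\bigl((z-t)^m,0,\ldots,0\bigr).
\]
By Proposition~\ref{prop:smoothing}, applied for $t\ne0$, the reference
disk $f_0$ is a limit of disks that avoid $\Sigma$ entirely. Parts (i) and
(ii) of Proposition~\ref{prop:slices} give
$\dim_{f_0}\cM(f_0)\ge d$. By part~(iii), the germ of $\cM(f_0)$ at $f_0$
then has a component $\cM^*$ of dimension exactly $d$.

Let $S$ be a component of $\{f\in\cM^*:f(0)=x\}$. For general $f\in S$,
part~(iii) and \eqref{eq:contacts} give
\[
 d-n\le\dim S\le d-\sum_j\mu_j(f)\,a(D_j)<d-n+1.
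\]
Hence $\dim S=d-n$, and Proposition~\ref{prop:extremal} shows that
$(X,x)\simeq(\C^n/G,0)$. We may take $G$ without reflections.

Suppose that $G$ has an element $\gamma\ne1$. Write its eigenvalues as
$e^{2\pi i\alpha_j}$ with $0<\alpha_j\le1$. At least two of the $\alpha_j$
are less than $1$. Replacing $\gamma$ by its inverse if necessary, we get
$\sum\alpha_j\le n-1$. The monomial valuation with weights $\alpha_j$ is
centered at the origin and takes integer values on $G$-invariant
functions. It therefore restricts to $q\ord_E$ on the quotient, for a
divisor $E$ and an integer $q\ge1$. Since the quotient map is \'etale in
codimension one, $q\,a(E)=\sum\alpha_j\le n-1$. The minimal log
discrepancy depends only on the analytic germ, so this is a
contradiction. Thus $G$ is trivial.
\end{proof}

\section{Free curves and the removal of contacts}\label{sec:smoothing}

We prove Proposition~\ref{prop:smoothing}. We first put
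Theorem~\ref{thm:Xu} in orbifold form, then treat one divisorial
contraction, and finally run a minimal model program over $X$.

\subsection{Free curves with divisible contacts}

A boundary $\Theta=\sum(1-1/r_i)\Theta_i$ on a normal variety $F$ defines
a smooth Deligne--Mumford stack over any open set where $F$ and
$\bigcup\Theta_i$ are smooth. It is obtained by taking the $r_i$th root of
each $\Theta_i$, and we call it the \emph{root stack}.

\begin{lemma}\label{lem:orbifold}
Let $(F,\Theta)$ be a projective klt pair of positive dimension, with
$\Theta$ as above and $L=-(K_F+\Theta)$ ample. Let $\cF$ be the root stack
over an open set $F^\circ$ whose complement has codimension at least two.
Then there is a morphism $g:\PP^1\to\cF$, nonconstant as a map to $F$,
with $g^*T_\cF$ globally generated.
\end{lemma}

\begin{proof}
Consider the projective cone
\[
 C=\operatorname{Proj}R[t],\qquad
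 R=\bigoplus_{i\ge0}H^0(F,\lfloor iL\rfloor),\qquad \deg t=1.
\]
Choose $q$ such that $qL$ is Cartier. The quotient of $C$ by the $q$th
roots of unity, acting on $t$, is the ordinary projective cone $C'$ over
$(F,qL)$. The map $C\to C'$ ramifies to order $q$ over the divisor
$F_\infty$ at infinity, to order $r_i$ over the cone on $\Theta_i$, and
over no other divisor. If $\Theta'$ denotes the cone over $\Theta$, then
$K_C$ is therefore the pullback of
\[
 K_{C'}+\Theta'+\Bigl(1-\frac1q\Bigr)F_\infty
 \sim_\Q-\frac2qF_\infty.
\]
This pair on $C'$ is klt. At the vertex this is
\cite[Lemma~3.1]{KollarSing}, and away from the vertex $C'$ is a line
bundle over $F$ with zero section $F_\infty$. Hence $C$ is a klt Fano
variety.

Over $F^\circ$, the complement of the vertex in $C$ is the coarse space of
the total space of the line bundle $-K_\cF$. Stabilizers act faithfully on
this line bundle. So the total space has nontrivial stabilizers only on
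the zero section over the $\Theta_i$, a set of codimension two. It follows
that an open set $C^\circ\subset C_{\reg}$, with complement of codimension
at least two, has a smooth morphism $\rho:C^\circ\to\cF$ whose fibers
contain no complete curve.

Theorem~\ref{thm:Xu} gives a free rational curve in $C_{\reg}$. A general
deformation $\bar g$ of it lies in $C^\circ$ \cite[II.3.7]{KollarRC}. Put
$g=\rho\circ\bar g$. Then $g^*T_\cF$ is a quotient of $\bar g^*T_C$.
\end{proof}

\subsection{One divisorial contraction}

\begin{lemma}\label{lem:graft}
Let $(V,E+\sum E_j)$ be a quasi-projective $\Q$-factorial dlt pair with
reduced boundary, and let $\varphi:V\to V'$ be an extremal divisorial
contraction of $E$. Let $m_j$ be positive integers such that
\[
 -\Bigl(K_V+E+\sum\bigl(1-\tfrac1{m_j}\bigr)E_j\Bigr)
 \quad\text{is $\varphi$-ample}.
\]
Let $Z'\subset V'$ be closed of codimension at least two, containing
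$\Sing V'$. Then there are an integer $m_E\ge1$ and a dense Zariski open
set $E^\circ\subset E\cap V_{\reg}$ with the following property.

If $\gamma:(\C,0)\to V$ is a holomorphic germ with $\gamma(0)\in E^\circ$,
and $\ord_0\gamma^*E$ is a finite multiple of $m_E$, then there is a
holomorphic germ $\phi:(\C^2,0)\to V'$ such that
\begin{enumerate}
\item[(a)] $\phi(z,0)=\varphi(\gamma(z))$;
\item[(b)] $\phi^{-1}(Z')\subset\{0\}$;
\item[(c)] off the origin, each divisor $\phi^*(\varphi_*E_j)$ is
divisible by $m_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{A rational curve through $\gamma(0)$.}
The pair $(V,E+\sum(1-1/m_j)E_j)$ is plt. So $E$ is normal, and adjunction
gives a klt pair $(E,\Theta)$. Outside a subset of codimension two in $E$,
the pair $(V,E+\sum E_j)$ has one of two local forms along $E$; see
\cite[Sections~3.3, 4.1 and~4.2]{KollarSing} and
\cite[Proposition~9.3]{GKKP}. Either it has simple normal crossings, with
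at most one $E_j$ present, or no $E_j$ is present and it is analytically
\[
 \bigl(\C^2,\{y_1=0\}\bigr)\big/\tfrac1q(1,b)\ \times\ \C^{n-2},
 \qquad \gcd(b,q)=1.
\]
The corresponding coefficients of $\Theta$ are $1-1/m_j$ and $1-1/q$.

Choose a Zariski open set $V^\circ\subset V$, with $E\setminus V^\circ$ of
codimension at least two in $E$, on which these descriptions hold along
$E$ and the pair has simple normal crossings off $E$. We may also require
\begin{equation}\label{eq:badset}
 \varphi^{-1}(Z')\cap V^\circ\subset E.
\end{equation}
Indeed, a subvariety of codimension at least two in $V$ that is not
contained in $E$ meets $E$ in codimension at least two. Let
$\cV\to V^\circ$ be the smooth Deligne--Mumford stack given by the
quotient charts and by the $m_j$th roots $\cE_j$ of the $E_j$. The divisor
$\cE\subset\cV$ over $E$ is smooth and is the root stack of $(E,\Theta)$
over $E\cap V^\circ$.

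Let $F$ be a connected component of a general fiber of $E\to\varphi(E)$.
Then $(F,\Theta|_F)$ satisfies the hypotheses of Lemma~\ref{lem:orbifold}.
By generic smoothness, its root stack $\cF\subset\cE$ has trivial normal
bundle. We obtain $g:\PP^1\to\cE$, contracted by $\varphi$, with
$g^*T_\cE$ globally generated. Since $-E$ is $\varphi$-ample,
\[
 m_E=-\deg g^*\cO_\cV(\cE)
\]
is a positive integer. The stack of morphisms $\PP^1\to\cE$ is algebraic
\cite[Theorem~1.1]{Olsson}, and evaluation at a point is smooth at $g$,
because $H^1(g^*T_\cE(-1))=0$. Hence maps with the same properties pass
through all points of a dense open set $E^\circ\subset E$. Shrink
$E^\circ$ so that it misses the $E_j$ and the points with nontrivial
stabilizer.

Now let $\gamma$ be as in the statement, with contact order $\ell$.
Composing with a cover of $\PP^1$, we obtain such a map $g$ through
$\gamma(0)$ with $g^*\cO_\cV(\cE)=\cO(-\ell)$.

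\smallskip\noindent\emph{A formal surface.}
Blow up the origin of the $(z,t)$-plane. Let $P\simeq\PP^1$ be the
exceptional curve, $I$ its ideal sheaf, and $P_i$ the thickening defined
by $I^i$. Then $I^i/I^{i+1}=\cO_P(i)$. The strict transform of the
$z$-axis meets $P$ transversally at a point $o$. Regard $g$ as a map on
$P_1=P$ with $g(o)=\gamma(0)$.

We extend $g$ successively to maps $\Phi_i:P_i\to\cV$ that agree with
$\gamma$ modulo $z^i$ on the axis, and that factor through $\cE$ for
$i\le\ell$. The passage from $\Phi_i$ to $\Phi_{i+1}$ is governed by the
bundle
\[
 g^*T_\cE(i)\quad(i<\ell),\qquad g^*T_\cV(i)\quad(i\ge\ell).
\]
The obstruction lies in its $H^1$, and the extensions form a torsor under
its $H^0$. In the second case the bundle is an extension of $\cO(i-\ell)$
by $g^*T_\cE(i)$. In both cases it is thus a sum of line bundles of
nonnegative degree. So an extension exists. Since evaluation at $o$ is
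surjective, the extension can be made to agree with $\gamma$ on the axis.

Let $\widehat\Phi$ be the resulting map on the formal completion along
$P$. Pulling back the ideal of $\cE$ by $\Phi_{\ell+1}$ gives a
homomorphism
\[
 \cO_P(\ell)=g^*\cO_\cV(-\cE)\longrightarrow I^\ell/I^{\ell+1}=\cO_P(\ell).
\]
It is nonzero at $o$, since $\gamma$ has contact order exactly $\ell$. It
is therefore an isomorphism, and
\begin{equation}\label{eq:pullbackE}
 \widehat\Phi^*\cE=\ell P.
\end{equation}

The ring of functions on the formal completion is $\C[[z,t]]$. Since
$\varphi$ contracts $g$, the composite $\varphi\circ\widehat\Phi$ is a
formal map $\hat\phi(z,t)$ to $V'$ satisfying (a). By
\eqref{eq:badset} and \eqref{eq:pullbackE}, no formal curve in the
$(z,t)$-plane is mapped into $Z'$. Hence the ideal of $Z'$ pulls back to
an ideal containing $(z,t)^s$ for some $s$.

The variety $V'$ is $\Q$-factorial. Let $b_j$ be a local equation, at
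$\varphi(\gamma(0))$, of a Cartier multiple $q_j\varphi_*E_j$. On $\cV$
its divisor is $q_jm_j\cE_j$ plus a multiple of $\cE$. By
\eqref{eq:pullbackE}, every irreducible factor of the nonzero power series
$b_j\circ\hat\phi$ occurs with multiplicity divisible by $q_jm_j$. Thus
\begin{equation}\label{eq:power}
 b_j\circ\hat\phi=\hat u_j^{\,q_jm_j},\qquad \hat u_j\in\C[[z,t]].
\end{equation}

\smallskip\noindent\emph{Convergence.}
In affine coordinates on $V'$, write
$\hat\phi=\varphi(\gamma(z))+t\hat\psi$. The equations of $V'$ and
\eqref{eq:power} form a system of analytic equations for $\hat\psi$ and
the $\hat u_j$. Artin's theorem \cite[Theorem~1.2]{Artin} gives a
convergent solution congruent to the formal one modulo $(z,t)^{s+1}$. The
resulting germ $\phi$ satisfies (a) and (c). By Nakayama's lemma, the
pullback of the ideal of $Z'$ still contains $(z,t)^s$, which gives (b).
\end{proof}

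\subsection{Descent along a minimal model program}

\begin{proof}[Proof of Proposition~\ref{prop:smoothing}]
Let $E_1,\ldots,E_p$ be the exceptional divisors of $\pi$. Then
\[
 K_Y+\sum E_j=\pi^*K_X+\sum a(E_j)E_j,\qquad a(E_j)>0.
\]
By \cite[Theorem~3.4]{Birkar}, a minimal model program for this pair over
$X$, with scaling of an ample divisor, terminates and contracts every
$E_j$. As $X$ is $\Q$-factorial, it ends at $X$:
\[
 Y=Y_0\dashrightarrow Y_1\dashrightarrow\cdots\dashrightarrow Y_l=X.
\]
We keep the names $E_j$ for the strict transforms. Each $Y_i$ is
$\Q$-factorial, is dlt with its reduced exceptional divisor, and is
isomorphic to $X$ over $X\setminus\Sigma$. There are finitely many steps.
So there is an $m_0$ such that each divisorial contraction satisfies the
ampleness hypothesis of Lemma~\ref{lem:graft} whenever all $m_j\ge m_0$.

\smallskip\noindent\emph{Choice of the multiplicities.}
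By descending induction on $i$, we choose an integer $m_j\ge m_0$ for each
$E_j$ present on $Y_i$, and a closed set $Z_i\subset Y_i$. This set will
have codimension at least two, lie over $\Sigma$, and contain
$\Sing Y_i$. Start with $Z_l=\Sigma$.

If $Y_i\dashrightarrow Y_{i+1}$ is a flip, let $Z_i$ be the union of the
flipping locus and the preimage of $Z_{i+1}$ in its complement. If
$\varphi:Y_i\to Y_{i+1}$ contracts $E_j$, apply Lemma~\ref{lem:graft} with
$E=E_j$ and $Z'=Z_{i+1}$. Choose a multiple $m_j\ge m_0$ of $m_E$, and put
\[
 Z_i=(E_j\setminus E_j^\circ)\cup
 \overline{\varphi^{-1}(Z_{i+1})\setminus E_j}.
\]
Finally set $Z=Z_0$ and $m=\prod m_j$.

Call a disk \emph{$i$-admissible at $z$} if its lift to $Y_i$ avoids $Z_i$
at $z$ and has contact order divisible by $m_j$ there with each $E_j$ on
$Y_i$. This is automatic when $f(z)\notin\Sigma$. The given disk is
$0$-admissible at all $z\ne0$, and $l$-admissibility means avoiding
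$\Sigma$. It therefore suffices to pass from $i$ to $i+1$ by an
arbitrarily small deformation that preserves the $1$-jet of the lift to
$Y$ at $0$.

For a flip no change is needed. For a contraction of $E$, an
$i$-admissible disk $f$ is already $(i+1)$-admissible, except at the
finitely many points $z_1\ne0$ where its lift meets $E$. We treat these
points one at a time. Lemma~\ref{lem:graft} gives a local family
$\phi_t(z)=\phi(z-z_1,t)$ in $Y_{i+1}$, deforming $f$ near $z_1$. For
small $t\ne0$, it is $(i+1)$-admissible on a fixed neighborhood of $z_1$.
It remains to glue $\phi_t$ to the rest of $f$.

\smallskip\noindent\emph{Gluing.}
Choose a regular function $h$ vanishing on $\Sigma$ with
$h\circ f\not\equiv0$. Choose vector fields $\partial_1,\ldots,\partial_n$
on $X$ that are independent at a general point of the disk. For large $M$,
the fields $h^M\partial_\alpha$ lift to every model $Y_0,\ldots,Y_l$ and
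vanish there at all points over $\Sigma$. For small $b\in\C^n$, let
$\sigma(y,b)$ be the time-one flow of $\sum b_\alpha h^M\partial_\alpha$,
starting at $y$. These flows are compatible on all models. They fix the
points over $\Sigma$ and multiply a local equation of any $E_j$ by a unit.
Consequently, replacing a map $\psi(z)$ by $\sigma(\psi(z),b(z))$, with
$b$ small and holomorphic, preserves admissibility at every point.

Choose a small $\epsilon>0$ and put
\[
 B_1=\{|z-z_1|\le2\epsilon\}\subset\D\setminus\{0\},\qquad
 B_2=\overline\D\setminus\{|z-z_1|<\epsilon\}.
\]
We may assume that $\phi_t$ is defined near $B_1$, and that on the annulus
$B_1\cap B_2$ the disk avoids $\Sigma$ and the fields form a frame along
it. On this annulus there is then a holomorphic map $\Gamma$ with
\[
 \sigma(\phi_t(z),b)=\sigma\bigl(f(z),\Gamma(z,t,b)\bigr),\qquad
 \Gamma(z,0,b)=b.
\]
We seek continuous maps $b_1:B_1\to\C^n$ and $b_2:B_2\to\C^n$, holomorphic
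in the interiors, such that $b_2=O(z^2)$ at $0$ and
\[
 \Gamma(z,t,b_1(z))=b_2(z)\quad\text{on }B_1\cap B_2.
\]
At $(t,b_1,b_2)=0$ the linearization is $(b_1,b_2)\mapsto b_1-b_2$. It has
a bounded right inverse: split a Laurent series about $z_1$, and subtract
the same linear polynomial from both parts to arrange $b_2=O(z^2)$. The
implicit function theorem gives solutions tending to zero with $t$.

The maps $\sigma(\phi_t,b_1)$ on $B_1$ and $\sigma(f,b_2)$ on $B_2$ now
define a disk in $X$, which tends to $f$ as $t\to0$. For $t\ne0$ it is
$(i+1)$-admissible on $B_1$. Its admissibility elsewhere is unchanged, and
so is the $1$-jet of its lift at $0$.
\end{proof}

\section{Dimensions of families of disks}\label{sec:slices}

We prove Proposition~\ref{prop:slices}, in the notation of
Section~\ref{subsec:slices}. Sections along a disk are always continuous
on $\overline\D$ and holomorphic in $\D$. The coordinates of $U$ identify
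the restriction to $\A$ of a section of $\tilde f^*T_Y$ with an element of
$H$.

\subsection{A vector bundle on the sphere}

For $f\in\cD$, glue $\tilde f^*T_Y$ on $\D$ to the trivial bundle on
$\{|z|>1/2\}\cup\{\infty\}$ by means of these coordinates. Call the
resulting bundle $\cT_f$. The sections of
$\cT_f(k-1)=\cT_f\otimes\cO((k-1)\infty)$ are exactly the sections $\xi$
of $\tilde f^*T_Y$ with $P_{\ge k}\xi=0$.

\begin{lemma}\label{lem:degree}
If $\cD$ is small enough, then $\deg\cT_f=\kappa(f_0)-\kappa(f)$ for all
$f\in\cD$.
\end{lemma}

\begin{proof}
The form $\pi^*\Omega$ gives a section of $(\det\cT_f)^{-r}$ over $\D$
with $r\kappa(f)$ zeros. On $\A$ it is a nowhere vanishing function in the
coordinate trivialization. Its winding number $\omega$ is the same for all
$f$ near $f_0$. Hence $-r\deg\cT_f=r\kappa(f)-\omega$. Since $\tilde f_0$
lies in $U$, the bundle $\cT_{f_0}$ is trivial, and so
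$\omega=r\kappa(f_0)$.
\end{proof}

The next lemma is uniform in $f$, although the lifts may degenerate in the
interior of the disk.

\begin{lemma}\label{lem:inverse}
There are $k\ge2$, a neighborhood $\cD$ of $f_0$, and a constant $C$ with
the following property. For every $f\in\cD$ and $c\in H_{\ge k}$, there is
a section $\xi$ of $z^2\,\tilde f^*(T_Y(-D))\subset\tilde f^*T_Y$ such
that
\[
 P_{\ge k}\xi=c,\qquad \|\xi\|_H\le C\|c\|_H.
\]
\end{lemma}

\begin{proof}
Multiply generators of the module of vector fields on $X$ by generators of
a high power of the ideal of $\pi(D)$. This gives finitely many sections
$\xi_i$ of $T_Y(-D)$ that span $T_Y$ off $D$. For functions $b_i$ in the
disk algebra, put
\[
 L_f(b)=P_{\ge k}\Bigl(z^2\sum_ib_i\,\xi_i\circ\tilde f\Bigr).
\]
The sections $z^2\xi_i\circ\tilde f_0$ are holomorphic near
$\overline\D$ and span $\C^n$ at each point other than $0$. For large $k$,
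the module they generate therefore contains $z^k\C^n$. So $L_{f_0}$ has a
bounded linear right inverse. The operator $L_f$ depends only on $w_f$,
and does so continuously in norm. Hence nearby $L_f$ have uniformly
bounded right inverses.
\end{proof}

Fix this $k$. Let $\cT_f'\subset\cT_f$ be the subsheaf that equals
$\tilde f^*T_Y(-\log D)$ near $0$ and equals $\cT_f$ elsewhere. It has
colength $\sum\mu_j(f)$, and contains the sections given by
Lemma~\ref{lem:inverse}.

Every class in $H^1(\PP^1,\cT'_f(k-1))$ is represented by a \v Cech
cocycle holomorphic near $\A$. By Lemma~\ref{lem:inverse}, such a cocycle
is the sum of a section over the disk and an element of $H_{<k}$. So it is
a coboundary. The same argument applies to $\cT_f(k-1)$. Riemann--Roch and
Lemma~\ref{lem:degree} now give
\begin{equation}\label{eq:RR}
 h^0\bigl(\cT_f(k-1)\bigr)=d-\kappa(f),\qquad
 h^0\bigl(\cT_f'(k-1)\bigr)=d-\kappa(f)-\sum_j\mu_j(f).
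\end{equation}

\subsection{Analytic structure and dimension estimates}

\begin{proof}[Proof of Proposition~\ref{prop:slices}]
Write $w_0=w_{f_0}$. An element $w\in H$ near $w_0$ comes from a disk if
and only if the $\C^N$-valued map $\pi\circ w$ extends holomorphically to
$\D$, that is,
\[
 \Psi(w):=P_{<0}(\pi\circ w)=0.
\]
Indeed, the extension $P_{\ge0}(\pi\circ w)$ takes values in $X$ by the
identity theorem, and it is close to $f_0$ by the maximum principle. Both
$\Psi$ and this extension depend holomorphically on $w$.

The matrix $J=d\pi\circ\tilde f_0$ is holomorphic near $\overline\D$ and
injective except at $0$. So $J'J=z^s\operatorname{Id}$ for some $s\ge0$
and some matrix $J'$ holomorphic near $\overline\D$. Define
\[
 \Psi'(w)=z^{-s}P_{<0}\bigl(J'\Psi(w)\bigr)\in H_{<-s}.
\]
Since $P_{<0}J'P_{\ge0}=0$, the differential of $\Psi'$ at $w_0$ is
$P_{<-s}$. By the implicit function theorem, the equation $\Psi'=0$
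expresses $w$ as a holomorphic function of $(u,c)$. Here $u$ is the finite
list of Laurent coefficients in degrees $-s,\ldots,k-1$, and
$c=P_{\ge k}w$.

After shrinking, $\cD$ is thus the closed subset of an open set in
$(u,c)$-space defined by the holomorphic equation $\Psi=0$. Fixing $c$
gives an analytic set in the finite-dimensional variable $u$. This is the
analytic structure on the slices.

\smallskip\noindent(i)
The set $\cC$ is closed in $\cD$, and its slices $\cC_c$ are analytic.
Suppose that $\cC_c$ has dimension $e$ at $u$. After a linear change of
coordinates, there is a small polydisk $Q'\times Q''$ about $u$, with
$\dim Q'=e$, such that $\cC_c$ misses the compact set
$\overline{Q'}\times\partial Q''$. The same holds for all nearby $c'$. The
projection $\cC_{c'}\cap(Q'\times Q'')\to Q'$ is then proper, hence
finite. So this set has dimension at most $e$.

\smallskip\noindent(ii)
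The continuous maps $\overline\D\to Y$ that are holomorphic in $\D$ form a
complex Banach manifold, whose tangent space at $\tilde f$ is the space of
sections of $\tilde f^*T_Y$ \cite[Theorem~1.1]{Forstneric}. By
Lemma~\ref{lem:inverse}, the map $\tilde g\mapsto P_{\ge k}(\tilde g|_\A)$
is a submersion at $\tilde f$. Its fiber is a manifold with tangent space
$H^0(\cT_f(k-1))$, of dimension $d-\kappa(f)$ by \eqref{eq:RR}. A section
is determined by its restriction to $\A$, so this manifold embeds locally
in $\cM(f)$.

\smallskip\noindent(iii)
The family $S_{\reg}\times\D\to X$ lifts to a meromorphic map to $Y$. Its
indeterminacy set has codimension at least two and lies over
$\{|z|<1/2\}$. The projection of this set to $S_{\reg}$ is therefore a
proper analytic subset. Near a general $f\in S$, the lifts thus form a
holomorphic family, and the orders $\mu_j$ are constant.

A tangent vector to $S$ at $f$ gives a section $\xi$ of $\cT_f(k-1)$,
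which determines that vector. Let $y_j$ be a local equation of $D_j$ at
$\tilde f(0)$. Then $y_j\circ\tilde g$ is divisible by $z^{\mu_j}$ for all
$g\in S$ near $f$. Differentiating shows that $dy_j(\xi)$ is divisible by
$z^{\mu_j}$. This says that $\xi$ is a section of $\cT_f'(k-1)$, and
\eqref{eq:RR} gives the bound.
\end{proof}

If $f$ avoids $\Sigma$, then the lifts of all nearby disks are close to
$\tilde f$. In that case the proof of (ii) shows that $\cM(f)$ is smooth
of dimension $d$ at $f$, with
\begin{equation}\label{eq:tangent}
 T_f\cM(f)=\{\text{sections $\eta$ of }f^*T_X:\ P_{\ge k}\eta=0\}.
\end{equation}

\section{Boundary frames and the extremal case}\label{sec:frames}

We prove Proposition~\ref{prop:extremal}. For tangent vectors at a smooth
point of $X$, write $\Omega(v_1,\ldots,v_n)$ for the value of $\Omega$ on
$(v_1\wedge\cdots\wedge v_n)^{\otimes r}$.

\subsection{Variations of the central derivative}

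\begin{lemma}\label{lem:frame}
There are constants $c_0,C_0>0$ with the following property. If
$f\in\cM(f_0)$ is near $f_0$ and avoids $\Sigma$, there are
$\eta_1,\ldots,\eta_n\in T_f\cM(f_0)$ such that
\[
 \eta_\alpha(0)=0,\qquad \|\eta_\alpha\|_H\le C_0,\qquad
 \bigl|\Omega(\eta_1'(0),\ldots,\eta_n'(0))\bigr|\ge c_0.
\]
\end{lemma}

\begin{proof}
Since $w_f-w_{f_0}\in H_{<k}$, the disk $f$ extends holomorphically across
the unit circle. Give $f^*T_X$ the metric induced from $\C^N$. By the
Wiener--Masani factorization theorem, in the form
\cite[Theorem~2.1]{BR}, it has a holomorphic frame $e_1,\ldots,e_n$ that
is smooth on $\overline\D$ and orthonormal on $\partial\D$; see also
\cite[Section~4]{DGX}.

The $e_\alpha$ are holomorphic maps to $\C^N$, so $|e_\alpha|\le1$ on
$\overline\D$. As $f(\A)$ stays in a fixed compact subset of
$X\setminus\Sigma$, the norms $\|e_\alpha\|_H$ are uniformly bounded. For
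the same reason, $|\Omega(e_1,\ldots,e_n)|\ge c_0>0$ on $\partial\D$. This
holomorphic function has no zeros, so the lower bound also holds at $0$.

Apply Lemma~\ref{lem:inverse} to $P_{\ge k}(ze_\alpha)$, obtaining a
section $\xi_\alpha$ that vanishes to order two at $0$. By
\eqref{eq:tangent}, $\eta_\alpha=ze_\alpha-\xi_\alpha$ is tangent to the
slice. It is uniformly bounded, and $\eta_\alpha'(0)=e_\alpha(0)$.
\end{proof}

\subsection{A frame on a finite cover}

\begin{lemma}\label{lem:cover}
Under the hypotheses of Proposition~\ref{prop:extremal}, there is a finite
surjective map of normal analytic germs $p:(Q,o)\to(X,x)$ such that
$p^*T_X$ has a holomorphic frame over $p^{-1}(X_{\reg})$.
\end{lemma}

\begin{proof}
Choose $d-n$ affine linear functions $\lambda$ of the coordinates $u$ such
that $f_0$ is an isolated point of
$\{f\in\cM^*:f(0)=x,\ \lambda(f)=0\}$. After choosing representatives and
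rescaling $\lambda$, the map
\begin{equation}\label{eq:covering}
 \cM^*\longrightarrow X_0\times\B_2,\qquad f\longmapsto(f(0),\lambda(f)),
\end{equation}
is finite. Here $X_0$ is a connected neighborhood of $x$, and $\B_\rho$ is
the ball of radius $\rho$ in $\C^{d-n}$. The source has pure dimension
$d$, and the target is normal of dimension $d$. So \eqref{eq:covering} is
an open branched covering, of some degree $\delta$.

By Proposition~\ref{prop:slices}(iii), a general member of $\cM^*$ avoids
$\Sigma$. Hence there is a proper analytic subset
$R\subset X_0\times\B_2$ outside which the covering is unbranched and
consists of disks avoiding $\Sigma$.

Let $y\in X_0\cap X_{\reg}$ be general, so that the fiber $R_y$ is a proper
subset of $\B_2$. Consider the compact set
\[
 K_y=\{f'(0):\ f\in\cM^*,\ f(0)=y,\ \lambda(f)\in\overline\B_1\}
 \subset T_yX.
\]
We claim that there are $v_1,\ldots,v_n\in K_y$ with
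\begin{equation}\label{eq:wronskian}
 |\Omega(v_1,\ldots,v_n)|\ge c_1,
\end{equation}
where $c_1>0$ is independent of $y$.

At a disk $f$ over $\{y\}\times(\B_1\setminus R_y)$, the functions
$\lambda$ are local coordinates on the fiber $\{f(0)=y\}$. The vectors
$\eta_\alpha$ of Lemma~\ref{lem:frame} are tangent to this fiber, and the
derivative of $f\mapsto f'(0)$ along $\eta_\alpha$ is $\eta_\alpha'(0)$.
In particular, $K_y$ spans $T_yX$. Choose $v_1,\ldots,v_n\in K_y$
maximizing the left side of \eqref{eq:wronskian}, and write
$f'(0)=\sum_\beta s_\beta(f)v_\beta$. By Cramer's rule, $|s_\beta|\le1$
whenever $\lambda(f)\in\B_1$.

Summing $\sum_\beta|s_\beta|^2$ over the $\delta$ sheets gives a
plurisubharmonic function on $\B_1\setminus R_y$ with values in
$[0,n\delta]$. It extends across $R_y$. The mass of its Laplacian on
$\B_{1/2}$ is thus bounded independently of $y$. Hence there is a disk $f$
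over $\B_{1/2}\setminus R_y$ at which
\[
 |\partial s_\beta/\partial\lambda|\le C_1\qquad(1\le\beta\le n),
\]
with $C_1$ independent of $y$. The numbers $|d\lambda(\eta_\alpha)|$ are
uniformly bounded by Lemma~\ref{lem:frame}. So at this disk the vectors
$\eta_\alpha'(0)$ have uniformly bounded coordinates in the basis
$v_1,\ldots,v_n$. This gives
\[
 c_0\le|\Omega(\eta_1'(0),\ldots,\eta_n'(0))|
 \le C_2\,|\Omega(v_1,\ldots,v_n)|,
\]
and proves \eqref{eq:wronskian}.

Now form the $n$-fold fiber product of $\cM^*$ over $X_0$. It is finite
and open over $X_0\times(\B_2)^n$, hence of pure dimension. Let
$\mathcal Q$ be the normalization of its reduction. The function
\[
 (f_1,\ldots,f_n)\longmapsto\Omega\bigl(f_1'(0),\ldots,f_n'(0)\bigr)
\]
is holomorphic on the part of $\mathcal Q$ over $X_{\reg}$. The complement
has codimension at least two, so the function extends to $\mathcal Q$. Let
$y\to x$ in \eqref{eq:wronskian}. By properness, there is a point
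$o\in\mathcal Q$ over $x$ at which the extended function is nonzero.

Fix the values of $\lambda(f_1),\ldots,\lambda(f_n)$ at $o$. This cuts out
a germ of pure dimension $n$ that is finite over $(X,x)$. Let $Q$ be the
normalization of one of its components. The sections
$f_1'(0),\ldots,f_n'(0)$ form the required frame.
\end{proof}

\subsection{Descent of the frame}

\begin{proof}[Proof of Proposition~\ref{prop:extremal}]
Replace the cover of Lemma~\ref{lem:cover} by its Galois closure, with
group $\Gamma$, and put $Q^\circ=p^{-1}(X_{\reg})$. Let $M$ be the module
of germs at $o$ of sections of $p^*T_X$ over $Q^\circ$. Since $Q$ is
normal and $Q\setminus Q^\circ$ has codimension at least two, $M$ is a
free $\cO_{Q,o}$-module of rank $n$.

The finite group $\Gamma$ acts on $M$. Choose an invariant linear
complement $M_0$ to $\mathfrak m_oM$. Every basis of $M_0$ is a frame over
$Q^\circ$, after shrinking $Q$. An element of $\Gamma$ that fixes a point
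of $Q^\circ$ acts trivially on the fiber of $p^*T_X$ there. It therefore
acts trivially on $M_0$.

Let $\Gamma_0$ be the kernel of the action on $M_0$, and put
$X'=Q/\Gamma_0$ and $G=\Gamma/\Gamma_0$. By the preceding paragraph, $G$
acts freely on the part of $X'$ over $X_{\reg}$. Thus $X'\to X$ is \'etale
in codimension one, and $X'$ is klt. A basis of $M_0$ descends to vector
fields $\partial_1,\ldots,\partial_n$ that form a frame outside a set of
codimension two. They extend to $X'$ by normality, and their wedge product
generates $\cO(-K_{X'})$.

It follows that $X'$ is smooth. This is the known klt case of the
Zariski--Lipman conjecture \cite{GKKP,Druel}, and we recall the short
argument. If $X'$ were singular, its functorial resolution would have an
exceptional divisor $E$. The local flows of the $\partial_\alpha$ lift to
this resolution and preserve $E$. So the lift of
$\partial_1\wedge\cdots\wedge\partial_n$ vanishes along $E$. The dual
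generator of $\cO(K_{X'})$ then has a pole along $E$, so that
$a(E;X',0)\le0$, contrary to the klt property.

Thus $(X,x)$ is the quotient of a smooth germ by the finite group $G$,
whose action can be linearized.
\end{proof}

\section{Applications}\label{sec:applications}

Terminal varieties are smooth in codimension two.
Theorem~\ref{thm:bound}, applied at a general point of $W$ together with
\eqref{eq:generic}, extends this fact to every codimension.

\begin{corollary}
Let $(X,\Delta)$ be log canonical and let $W\subset X$ be irreducible and
closed. Then $\mld_W(X,\Delta)\le\codim W$. If $W\subset\Sing X$, then
$\mld_W(X,\Delta)\le\codim W-1$.
\end{corollary}

Shokurov \cite{Sho04} proved that lower semicontinuity and the ascending
chain condition for minimal log discrepancies together imply the
termination of log flips for projective pairs. Theorem~\ref{thm:lsc}
removes the first hypothesis.

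\begin{corollary}
The ascending chain condition for minimal log discrepancies in dimensions
at most $n$ implies the termination of log flips for projective pairs of
dimension $n$.
\end{corollary}

Mumford proved that a normal surface singularity whose link is a sphere is
smooth. In higher dimensions this fails for the differentiable link, by
Brieskorn's examples. McLean \cite{McLean} showed that it holds in
dimension three for the link with its canonical contact structure, and
reduced the general case to Conjecture~\ref{conj:Shokurov}.

\begin{corollary}
Let $x$ be a normal point of an $n$-dimensional variety $X$, with $n\ge2$,
and suppose that $X$ is smooth on a punctured neighborhood of $x$. If the
link of $x$ is contactomorphic to the standard sphere $S^{2n-1}$, then $X$
is smooth at $x$.
\end{corollary}

\begin{proof}
By \cite{McLean}, the contact link determines that the singularity is
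numerically $\Q$-Gorenstein, with minimal discrepancy $n-1$. A numerically
log terminal singularity is $\Q$-Gorenstein \cite[Section~5]{BdFFU}. Hence
$\mld_x(X,0)=n$, and Theorem~\ref{thm:bound} applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ambro} F.~Ambro, \emph{On minimal log discrepancies}, Math. Res.
Lett. \textbf{6} (1999), 573--580.

\bibitem{Artin} M.~Artin, \emph{On the solutions of analytic equations},
Invent. Math. \textbf{5} (1968), 277--291.

\bibitem{BR} B.~Berndtsson and J.-P.~Rosay, \emph{Quasi-isometric vector
bundles and bounded factorization of holomorphic matrices}, Ann. Inst.
Fourier \textbf{53} (2003), 885--901.

\bibitem{Birkar} C.~Birkar, \emph{Existence of log canonical flips and a
special LMMP}, Publ. Math. IH\'ES \textbf{115} (2012), 325--368.

\bibitem{BCHM} C.~Birkar, P.~Cascini, C.~Hacon and J.~McKernan,
\emph{Existence of minimal models for varieties of log general type},
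J. Amer. Math. Soc. \textbf{23} (2010), 405--468.

\bibitem{BdFFU} S.~Boucksom, T.~de Fernex, C.~Favre and S.~Urbinati,
\emph{Valuation spaces and multiplier ideals on singular varieties}, in
Recent Advances in Algebraic Geometry, Cambridge Univ. Press, 2015,
29--51.

\bibitem{CT} J.-C.~Chen and H.-H.~Tseng, \emph{Rational curves on Campana
orbifolds}, arXiv:2611.15191.

\bibitem{CMSB} K.~Cho, Y.~Miyaoka and N.~I.~Shepherd-Barron,
\emph{Characterizations of projective space and applications to complex
symplectic manifolds}, Adv. Stud. Pure Math. \textbf{35} (2002), 1--88.

\bibitem{Drinfeld} V.~Drinfeld, \emph{On the Grinberg--Kazhdan formal arc
theorem}, arXiv:math/0203263.

\bibitem{Druel} S.~Druel, \emph{The Zariski--Lipman conjecture for log
canonical spaces}, Bull. Lond. Math. Soc. \textbf{46} (2014), 827--835.

\bibitem{DGX} Y.-H.~Du, B.~Guo and S.-Y.~Xie, \emph{Analytic construction
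of rational curves on Fano manifolds}, arXiv:2609.11612.

\bibitem{EM} L.~Ein and M.~Musta\c{t}\u{a}, \emph{Inversion of adjunction
for local complete intersection varieties}, Amer. J. Math. \textbf{126}
(2004), 1355--1365.

\bibitem{EMY} L.~Ein, M.~Musta\c{t}\u{a} and T.~Yasuda, \emph{Jet schemes,
log discrepancies and inversion of adjunction}, Invent. Math.
\textbf{153} (2003), 519--535.

\bibitem{Forstneric} F.~Forstneri\v c, \emph{Manifolds of holomorphic
mappings from strongly pseudoconvex domains}, Asian J. Math. \textbf{11}
(2007), 113--126.

\bibitem{GKKP} D.~Greb, S.~Kebekus, S.~Kov\'acs and T.~Peternell,
\emph{Differential forms on log canonical spaces}, Publ. Math. IH\'ES
\textbf{114} (2011), 87--169.

\bibitem{GK} M.~Grinberg and D.~Kazhdan, \emph{Versal deformations of
formal arcs}, Geom. Funct. Anal. \textbf{10} (2000), 543--555.

\bibitem{KM} S.~Keel and J.~McKernan, \emph{Rational curves on
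quasi-projective surfaces}, Mem. Amer. Math. Soc. \textbf{140} (1999),
no.~669.

\bibitem{KollarRC} J.~Koll\'ar, \emph{Rational Curves on Algebraic
Varieties}, Springer, 1996.

\bibitem{KollarSing} J.~Koll\'ar, \emph{Singularities of the Minimal Model
Program}, Cambridge Univ. Press, 2013.

\bibitem{LT} B.~Lehmann and S.~Tanimoto, \emph{Fano orbifolds admit free
Campana curves}, arXiv:2609.37513.

\bibitem{LiZhou} C.~Li and Z.~Zhou, \emph{Minimal log discrepancy and
orbifold curves}, preprint, 2025.

\bibitem{McLean} M.~McLean, \emph{Reeb orbits and the minimal discrepancy
of an isolated singularity}, Invent. Math. \textbf{204} (2016), 505--594.

\bibitem{Mori} S.~Mori, \emph{Projective manifolds with ample tangent
bundles}, Ann. of Math. \textbf{110} (1979), 593--606.

\bibitem{Nakamura} Y.~Nakamura, \emph{On semi-continuity problems for
minimal log discrepancies}, J. Reine Angew. Math. \textbf{711} (2016),
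167--187.

\bibitem{NS22} Y.~Nakamura and K.~Shibata, \emph{Inversion of adjunction
for quotient singularities}, Algebr. Geom. \textbf{9} (2022), 214--251.

\bibitem{NS24} Y.~Nakamura and K.~Shibata, \emph{A counterexample to the
PIA conjecture for minimal log discrepancies}, preprint, 2024.

\bibitem{Olsson} M.~Olsson, \emph{Hom-stacks and restriction of scalars},
Duke Math. J. \textbf{134} (2006), 139--164.

\bibitem{Sho88} V.~V.~Shokurov, \emph{Problems about Fano varieties}, in
Birational Geometry of Algebraic Varieties: Open Problems, Katata, 1988,
30--32.

\bibitem{Sho02} V.~V.~Shokurov, \emph{Letters of a bi-rationalist IV.
Geometry of log flips}, in Algebraic Geometry, de Gruyter, 2002, 313--328.

\bibitem{Sho04} V.~V.~Shokurov, \emph{Letters of a bi-rationalist V.
Minimal log discrepancies and termination of log flips}, Proc. Steklov
Inst. Math. \textbf{246} (2004), 315--336.

\bibitem{Xu} Z.~Xu, \emph{Free rational curves on singular Fano
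varieties}, arXiv:2611.30137.

\end{thebibliography}

\end{document}
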